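# Random Fourier sections and restricted isometries with $s\log^{1+o(1)}N$ rows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $Cs\log N(\log\log N)^5$ random rows of the $N\times N$ discrete Fourier matrix have the restricted isometry property of order $s$. This establishes the conjectured bound $O(s\log N)$ up to iterated logarithms. For $s=N^\alpha$ the best previous bound was of order $s\log^2N$, which is optimal for Walsh matrices. We also determine, up to a factor $(\log\log N)^{1/2+o(1)}$, the diameter of the section of the $\ell_1$ ball by the kernel of $m\le N^{1-c}$ random Fourier rows.

## 1. Introduction

Let $G$ be a finite abelian group of order $N$, with a symmetric nondegenerate bicharacter $e(a,x)$. The main case is $G=\mathbb Z/N\mathbb Z$ with $e(a,x)=\exp(2\pi \mathrm i ax/N)$. Let $x_1,\dots,x_m$ be independent uniform points of $G$. For $u\in\mathbb C^G$ put
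$$\hat u(x)=\sum_a u(a)e(a,x),\qquad \Gamma u=m^{-1/2}\big(\hat u(x_1),\dots,\hat u(x_m)\big).$$

Mendelson [Me] asks for the typical diameter of the section of a convex body by the kernel of a matrix with independent isotropic rows. For the $\ell_1$ ball $B_1^N$ and $m$ bounded rows he proves the bound $C\sqrt{\log N/m}$, under a small-ball condition. Fourier rows, the principal example of bounded isotropic rows, violate that condition.

The usual approach for Fourier rows is the *restricted isometry property* of order $s$: $\big|\|\Gamma u\|_2^2-\|u\|_2^2\big|\le\delta\|u\|_2^2$ for all $s$-sparse $u$. For fixed $\delta$, the following numbers of rows were known to suffice.

| Authors | Order of $m$ |
|---|---|
| Candès–Tao [CT] | $s\log^6N$ |
| Rudelson–Vershynin [RV] | $s\log^2s\,\log(s\log N)\log N$ |
| Cheraghchi–Guruswami–Velingker [CGV] | $s\log^3s\log N$ |
| Bourgain [Bo] | $s\log s\log^2N$ |
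| Haviv–Regev [HR] | $s\log^2s\log N$ |
| Burstein–Iosevich–Krause [BIK] | $s\log(2s)\log(2eN/s)$ |

To my knowledge, the last result also gives the best previous bound for the diameter in the range $m=N^\alpha$.

All these proofs apply to the Walsh group $(\mathbb Z/2\mathbb Z)^n$, where the last bound is optimal. Błasiok, Lopatto, Luh, Marcinek and Rao [BLLMR] showed that with $cs\log s\log(N/s)$ random Walsh rows the kernel contains an $s$-sparse vector, provided $\min(s,N/s)\ge\log^CN$.

For cyclic groups it is widely conjectured that $O(s\log N)$ rows suffice; see [RV], [BLLMR, §1] and [Ba, Open Problem 6.1]. We prove this up to iterated logarithms.

Let $\sigma$ be the logarithm of the number of subgroups of $G$. If $G$ has $r$ generators, then so does each subgroup, and $\sigma\le r\log N$. In particular, $\sigma\le\log N$ for cyclic groups.

**Theorem 1.** For every $\delta\in(0,1)$ there is $C_\delta$ such that the following holds for all $G$ with $N\ge100$ and all $s\ge1$.

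(a) If $m\ge C_\delta s\big(\sigma+\log N\,\log\log N\,(\log\log\log N)^2\big)$, then with probability at least $1-N^{-10}$,
$$\|\Gamma u\|_2^2\ge(1-\delta)\|u\|_2^2\quad\text{whenever }\|u\|_1\le\sqrt s\,\|u\|_2 .$$

(b) If $m\ge C_\delta s\big(\sigma+\log N(\log\log N)^5\big)$, then with probability at least $1-N^{-10}$,
$$\big|\|\Gamma u\|_2^2-\|u\|_2^2\big|\le\delta\|u\|_2^2\quad\text{whenever }\|u\|_1\le\sqrt s\,\|u\|_2 .$$
In particular, $\Gamma$ has the restricted isometry property of order $s$.

**Corollary 2.** Let $G$ be cyclic and put $\Theta=\log N\,\log\log N\,(\log\log\log N)^2$. With probability at least $1-N^{-10}$,
$$\operatorname{diam}(B_1^N\cap\ker\Gamma)\le C\sqrt{\Theta/m},$$
and $\ell_1$ minimization recovers from $\Gamma u$ every $u$ with at most $cm/\Theta$ nonzero entries.

*Proof.* Apply (a) with $s=4cm/\Theta$; the case $s<1$ is trivial. Every nonzero $u\in\ker\Gamma$ then has $\|u\|_2<\|u\|_1/\sqrt s$, which bounds the diameter. It also gives $\|u1_S\|_1<\|u\|_1/2$ for $|S|\le s/4$. This is the null space property, which is equivalent to exact recovery [FR, Ch. 4]. ∎

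**Sharpness.** Any restricted isometry of order $s$ with small $\delta$ has at least $cs\log(eN/s)$ rows. For $m\le N/4$, any section of $B_1^N$ of codimension $m$ has diameter at least $c\min\{1,\sqrt{\log(eN/m)/m}\}$ (Garnaev–Gluskin). See [FR, Ch. 10] for both facts.

So for cyclic groups and $s,m\le N^{1-c}$, our bounds are optimal up to iterated logarithms. I do not remove those factors, and the exact conjecture remains open. The Walsh example shows that the term $\sigma$ cannot be omitted.

**Method.** The main new step is Proposition 6. Suppose that $|\hat u|\ge\eta$ on nearly as many points as Parseval's identity allows. Roughly speaking, we locate a fixed proportion of the mass of $u$ using about $\eta^{-2}\log N$ bits, where general arguments need $\eta^{-2}\log^2N$.

For large $\eta$ we use Freiman's theorem. For small $\eta$ we take random samples on both sides of the Fourier transform. We prove that the two sets on which these samples are inaccurate obey an uncertainty principle. It follows that two nearly extremal configurations with the same samples must overlap.

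Several ingredients are borrowed:

- The random samples come from Maurey's empirical method.
- Lemma 4 is the multiplicative-weights argument going back to Littlestone [Li]. Its use in Lemma 5 is close to Lee [Le].
- Keeping one entropy potential across all scales, and counting records of mistakes, is the method of [BIK]. The decomposition into levels appears in [Bo, HR].
- As in [Me], we treat the lower bound separately from the upper bound.

## 2. Notation and tools

The letters $C,c$ denote positive absolute constants, which may change from line to line. We may assume $s\le N$. We may also assume that $N$ is large in terms of $\delta$, since for bounded $N$ Theorem 1 follows from the law of large numbers.

Norms refer to counting measure. We write $\mu$ for the uniform probability on $G$ and $\mu_m$ for the empirical measure of $x_1,\dots,x_m$. Thus $\mu(|\hat u|^2)=\|u\|_2^2$ and $\mu_m(|\hat u|^2)=\|\Gamma u\|_2^2$. Put
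$$e_a=e(a,\cdot),\qquad |u|(U)=\sum_{a\in U}|u(a)|,\qquad [u,v]=\sum_a u(a)\hat v(a)=\sum_x v(x)\hat u(x).$$

For $A>0$, call $u$ *$A$-flat* if $\|u\|_1\le1$ and $\|u\|_\infty\le1/A$. Then $\|u\|_2^2\le 1/A$, so Parseval's identity gives
$$|\{|\hat u|\ge\eta\}|\le N/(A\eta^2).\tag{1}$$

For a parameter $L\ge\log N$, set
$$\lambda=\lambda(L)=\log L\,(\log\log L)^2,\qquad \Lambda=\Lambda(L)=\sigma+\lambda\log N .$$
The letter $Q$ always denotes $\exp(C\lambda)$, where $C$ may change between occurrences.

### Concentration

We use two standard inequalities.

*Matrix Freedman inequality* [Tr]. Let $D_j$ be Hermitian martingale differences of dimension at most $N$. Suppose that $\|D_j\|\le\rho$ and $\|\sum_j\mathbb E_{j-1}D_j^2\|\le V$ almost surely. Then with probability at least $1-N^{-2}$,
$$\Big\|\sum_jD_j\Big\|\le C\big(\sqrt{V\log N}+\rho\log N\big).$$

*Talagrand's inequality* [BLM, Ch. 12]. Let $\Delta=\sup_\psi|\mu_m(\psi)-\mu(\psi)|$, over a class of functions with $0\le\psi\le1$ and $\mu(\psi^2)\le V$. Then with probability at least $1-e^{-t}$,
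$$\Delta\le2\mathbb E\Delta+C\sqrt{Vt/m}+Ct/m.$$

### Additive structure

Let $\mathsf E(Z)$ be the number of solutions of $z_1+z_2=z_3+z_4$ in $Z$.

**Lemma 3.** There is a family $\mathcal P$ of subsets of $G$, with $\log|\mathcal P|\le C\Lambda$, that has the following property. If $Z\neq\emptyset$ and $\mathsf E(Z)\ge L^{-22}|Z|^3$, then some $P\in\mathcal P$ satisfies $|P|\le Q|Z|$ and $|P\cap Z|\ge|Z|/Q$.

*Proof.* The Balog–Szemerédi–Gowers theorem [TV1, §2.5] gives $Z'\subset Z$ with $|Z'|\ge L^{-C}|Z|$ and $|Z'+Z'|\le L^C|Z'|$.

Raghavan's theorem [Ra, Theorem 1.4] states that a set $Z'$ of doubling at most $D$ is covered by $e^d$ translates of a set $H+\phi(K\cap\mathbb Z^r)$ of size at most $e^d|Z'|$, where
$$r\le d=O(\log(3D)\log\log(3D)).$$
Here $H$ is a subgroup, $\phi:\mathbb Z^r\to G$ is a homomorphism, and $K$ is a symmetric convex body. In our case we may take an integer $d\le C\log L\log\log L$.

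By the discrete John theorem [TV2], $K\cap\mathbb Z^r$ contains a symmetric progression $P_0$ of rank at most $r$ with $|P_0|\ge d^{-Cd}|K\cap\mathbb Z^r|$. Considering residues modulo 4 shows that $|2K\cap\mathbb Z^r|\le4^r|K\cap\mathbb Z^r|$. Ruzsa's covering lemma therefore covers $K\cap\mathbb Z^r$ by $d^{Cd}$ translates of $P_0-P_0$, and hence by $Q$ translates of $P_0$. So some translate of $H+\phi(P_0)$ has the required properties.

Let $\mathcal P$ consist of all sets $x+H+\{\sum_{i\le d}n_ig_i:|n_i|\le N_i\}$ with $x,g_i\in G$ and $0\le N_i<N$. There are at most $e^\sigma N^{2d+1}$ of them. ∎

### Multiplicative weights

We write $\mathrm{KL}$ for relative entropy, and $\langle\pi,\varphi\rangle=\sum_k\pi_k\varphi_k$.

**Lemma 4.** Let $\pi$ and $w>0$ be probability vectors, and let $\varphi$ be a complex vector with $\|\varphi\|_\infty\le2$. Suppose $|\langle\pi-w,\varphi\rangle|>\eta$. Then for some $\zeta\in\{\pm1,\pm \mathrm i\}$, the probability vector $w'\propto w\exp(\frac\eta8\operatorname{Re}(\zeta\varphi))$ satisfies
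$$\mathrm{KL}(\pi\|w')\le \mathrm{KL}(\pi\|w)-\eta^2/32 .$$

*Proof.* Choose $\zeta$ so that $g=\operatorname{Re}(\zeta\varphi)$ has $\langle\pi-w,g\rangle\ge\eta/2$, and put $t=\eta/8$. By Hoeffding's lemma, the decrease is
$$t\langle\pi,g\rangle-\log\langle w,e^{tg}\rangle\ge t\eta/2-2t^2=\eta^2/32.\qquad∎$$

We call $w\mapsto w'$ an *update*. It is determined by $w,\varphi,\eta$ and two bits.

Let $\Omega=\{\pm1\pm \mathrm i\}$. Its convex hull contains the unit disc. So for $\|u\|_1\le1$ we can fix numbers $\pi_u(a,\omega)\ge0$ with
$$\sum_{\omega\in\Omega}\pi_u(a,\omega)=|u(a)|,\qquad\sum_{\omega\in\Omega}\pi_u(a,\omega)\,\omega=u(a).$$
Give the remaining mass $1-\|u\|_1$ to a dummy index $*$. With $\varphi_x(a,\omega)=\omega e(a,x)$ and $\varphi_x(*)=0$, we have $\hat u(x)=\langle\pi_u,\varphi_x\rangle$.

**Lemma 5.** Let $W\subset G$ with $|W|\le DB$, where $D\ge2$, and let $0<\eta\le1$. The set of $B$-flat vectors supported in $W$ contains an $\eta$-net for the distance $\|\hat v-\hat v'\|_\infty$ of size at most $\exp(C\eta^{-2}\log D\log N)$.

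*Proof.* Start with $w$ giving mass $1/2$ to $*$ and spreading the rest uniformly on $W\times\Omega$. Then $\mathrm{KL}(\pi_v\|w)\le\log(8D)$. Update as long as some $x$ has $|\langle\pi_v-w,\varphi_x\rangle|>\eta/2$. There are at most $128\eta^{-2}\log(8D)$ updates, with at most $4N$ possibilities each. Choose one $v$ for each final $w$ that occurs. ∎

## 3. Locating nearly extremal pairs

In this section fix $A,B>0$, $0<\eta\le1$ and $L\ge\log N$ with
$$N/(AB)\le L\eta^2.\tag{2}$$
Call a pair $(u,v)$ *critical* if:

1. $\|u\|_1=\|v\|_1=1$, $u$ is $A$-flat, and $v$ is $B$-flat;
2. $|[u,v]|\ge\eta$, $|\hat v|\ge\eta/2$ on $\operatorname{supp}u$, and $|\hat u|\ge\eta/2$ on $\operatorname{supp}v$;
3. whenever $|u'|\le|u|$ and $|v'|\le|v|$ pointwise,
$$|[u',v']|\le2\eta\sqrt{\|u'\|_1\|v'\|_1}.\tag{3}$$

Call a family *small* if it has at most $\exp(C\eta^{-2}\Lambda)$ members.

**Proposition 6.** There is a small family $\mathcal U$ of sets of size at most $QA$, depending only on $G,A,B,\eta,L$, such that every critical pair has $|u|(U)\ge c$ for some $U\in\mathcal U$.

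The following lemma transfers information from one side of the Fourier transform to the other.

**Lemma 7.** Let $\mathcal W$ be a small family of sets of size at most $QB$. There is a small family $\mathcal U$ of sets of size at most $QA$ with this property: if $v'$ is $(B/Q)$-flat and supported in a member of $\mathcal W$, then $\{|\hat v'|\ge\eta/120\}$ lies in a member of $\mathcal U$.

*Proof.* For each $W\in\mathcal W$, take the $(\eta/240)$-net of Lemma 5 for the $(B/Q)$-flat vectors on $W$. For each net point $v''$, put $\{|\hat v''|\ge\eta/240\}$ in $\mathcal U$. By (1) and (2), this set has size at most $CNQ/(B\eta^2)\le CLQA$. ∎

### 3.1. Proof of Proposition 6 when $\eta\ge L^{-10}$

Let $(u,v)$ be critical. By (1) and (2), $|\operatorname{supp}v|\le4LB$. Hence
$$Z_0=\{x:|v(x)|\ge1/(800LB)\}$$
carries all but at most $1/200$ of the mass of $|v|$.

Let $Z\subset Z_0$ have $|v|(Z)\ge1/200$, so that $B/200\le|Z|\le4LB$. Choose $z$ with $|z|=1_Z$ and $[u,z]=\sum_{x\in Z}|\hat u(x)|$. By Hölder's inequality,
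$$(\eta|Z|/2)^4\le\sum_a|u(a)||\hat z(a)|^4\le N\,\mathsf E(Z)/A .$$
Thus $\mathsf E(Z)\ge\eta^2|Z|^3/(3200L)\ge L^{-22}|Z|^3$. Lemma 3 gives $P\in\mathcal P$ with $|P|\le QB$ and $|v|(P\cap Z)\ge1/Q$.

Removing such pieces one after another, we obtain disjoint sets $Z_i\subset P_i\in\mathcal P$, for $i\ge1$, with
$$|P_i|\le QB,\qquad q_i:=|v|(Z_i)\ge1/Q,\qquad\sum_iq_i\ge0.99 .$$
Put $v_*=\sum_{i\ge1}v1_{Z_i}$. By (3), $|[u,v_*]|\ge0.8\eta$.

Consider the random vector that equals $v1_{Z_i}/q_i$ with probability $q_i$, and is $0$ otherwise. Its mean is $v_*$ and its Fourier transform is bounded by 1. Let $v'$ be the average of $\ell=\lceil100\eta^{-2}\rceil$ independent copies. Then $\mathbb E|\hat v'(a)-\hat v_*(a)|\le\eta/10$ for each $a$. Fix an outcome with
$$\sum_a|u(a)|\,|\hat v'(a)-\hat v_*(a)|\le\eta/10 .$$

For $T=\{|\hat v'|\ge\eta/10\}$ we get $|[u1_{T^c},v_*]|\le0.2\eta$. Hence $|[u1_T,v_*]|\ge0.6\eta$, and (3) gives $|u|(T)\ge0.09$.

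The vector $v'$ is $(B/Q)$-flat. It is supported in a union of at most $\ell$ members of $\mathcal P$, each of size at most $QB$. These unions form a small family, and $\ell\le101L^{20}\le Q$. Lemma 7 completes the proof. ∎

### 3.2. An uncertainty principle for sampling errors

For the rest of the section let $\eta<L^{-10}$. Put $\ell=\lceil C_0\eta^{-2}\log L\rceil$, with $C_0$ a large absolute constant. A *sample* of a vector $u$ with $\|u\|_1=1$ is the random function
$$F_u=\frac1\ell\sum_{j=1}^\ell\omega_je_{a_j},$$
where the $(a_j,\omega_j)$ are independent with law $\pi_u$. Its mean is $\hat u$. Its *error set* is $\{|F_u-\hat u|>\eta/8\}$.

**Lemma 8.** Let $\Phi$ be a positive linear map from $\mathbb C^G$ to matrices of dimension at most $N$, with $\|\Phi(g)\|\le\|g\|_\infty$. Suppose that for all $g$ and both signs,
$$\Big\|\sum_a|u(a)|\,\Phi(ge_{\pm a})^*\Phi(ge_{\pm a})\Big\|\le\kappa\|g\|_\infty^2 .$$
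Then with probability at least $1-N^{-2}$, the error set $R$ of $F_u$ satisfies
$$\|\Phi(1_R)\|\le C\big(L^{-9}+\sqrt{\kappa L}\big).$$

*Proof.* Put $\xi=\sqrt\ell(F_u-\hat u)$ and $t=\eta\sqrt\ell/8-1$. Choose a smooth $\phi:\mathbb C\to[0,1]$ that vanishes for $|z|\le t$, equals 1 for $|z|\ge t+1$, and has first and second derivatives bounded by $C$. Then $1_R\le\phi(\xi)$. By Hoeffding's inequality,
$$\mathbb E\phi(\xi(x))\le4e^{-t^2/8}\le L^{-9}\quad\text{for every }x.$$
By positivity of $\Phi$, it remains to bound $\Phi(\phi(\xi))-\mathbb E\Phi(\phi(\xi))$.

Let $\mathbb E_j$ be conditional expectation given the first $j$ pairs $(a_i,\omega_i)$, and let $\zeta_j=\ell^{-1/2}\omega_je_{a_j}$. The function
$$\phi_{j,x}(z)=\mathbb E_{j-1}\,\phi\big(z+\xi(x)-\zeta_j(x)\big)$$
is determined by the first $j-1$ pairs and has the same derivative bounds as $\phi$. By independence and Taylor's formula,
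$$\mathbb E_j\phi(\xi(x))=\phi_{j,x}(\zeta_j(x))=\phi_{j,x}(0)+\operatorname{Re}\big(g_j(x)\zeta_j(x)\big)+r_j(x).$$
Here $g_j$ is determined by the first $j-1$ pairs, $|g_j|\le C$, and $|r_j|\le C/\ell$.

So the Doob martingale of $\Phi(\phi(\xi))$ has differences $D_j=Y_j-\mathbb E_{j-1}Y_j$, where
$$Y_j=\tfrac12(X_j+X_j^*)+\Phi(r_j),\qquad X_j=\Phi(g_j\zeta_j).$$
We have $\|D_j\|\le C/\sqrt\ell$. Since $X_j^*=\Phi(\overline{g_j\zeta_j})$, the hypothesis with both signs gives
$$\mathbb E_{j-1}D_j^2\preceq\mathbb E_{j-1}Y_j^2\preceq\mathbb E_{j-1}(X_j^*X_j+X_jX_j^*)+C\ell^{-2}\,\mathrm{Id}\preceq C(\kappa/\ell+\ell^{-2})\,\mathrm{Id}.$$
Freedman's inequality bounds the deviation by
$$C\sqrt{(\kappa+1/\ell)\log N}+C\log N/\sqrt\ell.$$
The lemma follows because $\log N\le L$ and $\ell\ge L^{20}$. ∎

**Lemma 9.** For every critical pair there are outcomes of $F_v$ and $F_u$ whose respective error sets $R$ and $R^*$ satisfy:

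(i) $|u|(R)\le CL^{-9}$ and $|v|(R^*)\le CL^{-9}$;

(ii) $|[u',v']|\le\eta/5$ for *all* $A$-flat $u'$ supported in $R$ and *all* $B$-flat $v'$ supported in $R^*$.

*Proof.* Take the two samples independently. First apply Lemma 8 to $F_v$ and each of the $2N$ scalar maps
$$\Phi(g)=\sum_a|u(a)|\,g(b\pm a),\qquad b\in G.$$
By Parseval's identity and (2), for either sign in $e_{\pm x}$,
$$\sum_x|v(x)|\,|\Phi(ge_{\pm x})|^2\le\frac NB\|u\|_2^2\|g\|_\infty^2\le L^{-19}\|g\|_\infty^2 .$$
So with probability at least $1-2/N$,
$$\sum_a|u(a)|\,1_R(b\pm a)\le CL^{-9}\quad\text{for all }b\text{ and both signs}.\tag{4}$$
Taking $b=0$ gives the first half of (i). By symmetry, the second half also holds with probability at least $1-2/N$.

Now fix $F_v$ satisfying (4). Let $\Pi$ be the orthogonal projection of $\ell_2(G)$ onto $\operatorname{span}\{e_b:b\in R\}$, and let $M_g$ denote multiplication by $g$. Apply Lemma 8 to $F_u$ and $\Phi(g)=\Pi M_g\Pi$. We have
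$$\Phi(ge_{\pm a})^*\Phi(ge_{\pm a})=\Pi M_g^*\,\big(M_{e_{\pm a}}^*\Pi M_{e_{\pm a}}\big)\,M_g\Pi .$$
The operator in parentheses maps $e_b$ to $1_R(b\pm a)e_b$. By (4), the hypothesis of Lemma 8 holds with $\kappa=CL^{-9}$.

Hence $\|\Pi M_{1_{R^*}}\Pi\|\le CL^{-4}$ with probability at least $1-N^{-2}$. For $u',v'$ as in (ii), $\hat u'$ lies in the range of $\Pi$. Therefore
$$|[u',v']|\le\|1_{R^*}\hat u'\|_2\|v'\|_2\le CL^{-2}\sqrt{N/(AB)}\le CL^{-3/2}\eta\le\eta/5.\qquad∎$$

### 3.3. Proof of Proposition 6 when $\eta<L^{-10}$

Assign to each critical pair one outcome $(F_u,F_v)$ given by Lemma 9, and call it the *sketch* of the pair. There are at most $(4N)^{2\ell}$ sketches, so they form a small family.

For each sketch that occurs, choose one critical pair $(u_0,v_0)$ having it. Let $R_0,R_0^*$ be the error sets of this pair, and put
$$S=\{|\hat v_0|\ge\eta/4\},\qquad S^*=\{|\hat u_0|\ge\eta/4\}.$$
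These sets depend only on the sketch. By (1) and (2), $|S|\le16LA$ and $|S^*|\le16LB$.

Let $(u,v)$ be any critical pair with the same sketch, and let $R,R^*$ be its error sets. Outside $R\cup R_0$ we have $|\hat v-\hat v_0|\le\eta/4$. The same holds on the other side. Hence
$$\operatorname{supp}u\setminus R_0\subset S\cup R,\qquad\operatorname{supp}v\setminus R_0^*\subset S^*\cup R^* .$$
Lemma 9(ii), applied to $(u_0,v_0)$, gives $|[u1_{R_0},v1_{R_0^*}]|\le\eta/5$. Bounding the rest of $[u,v]$ by (3), we obtain
$$0.8\eta\le2\eta\sqrt{|u|(S\cup R)}+2\eta\sqrt{|v|(S^*\cup R^*)} .$$
By Lemma 9(i), either $|u|(S)\ge1/30$ or $|v|(S^*)\ge1/30$.

We put all the sets $S$ in $\mathcal U$, which deals with the first case.

In the second case, choose $v'$ with $|v'|=|v|1_{S^*}$ and $[u,v']\ge\eta/60$. This is possible because $|\hat u|\ge\eta/2$ on $\operatorname{supp}v$. For $T=\{|\hat v'|\ge\eta/120\}$ we get $|[u1_T,v']|\ge\eta/120$, so $|u|(T)\ge240^{-2}$ by (3). Lemma 7, applied to the family of all the sets $S^*$, completes the proof. ∎

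## 4. Approximation at all scales

Let
$$\mathcal K=\{u:\|u\|_1\le1,\ \|u\|_2^2\le1/s\},\qquad J=\lceil\log_2N\rceil .$$

Suppose that an object $X(u)$ and an integer $h(u)\ge\log N$ are assigned to every $u\in\mathcal K$. We say that $X$ has *cost* $h$ if, for every $t$, the set $\{X(u):h(u)\le t\}$ has at most $e^t$ elements. We use two simple facts.

- If a rule independent of $u$ reconstructs $X(u)$ from at most $h(u)$ bits, then $X$ has cost $h$.
- If $X,X'$ have costs $h,h'$, then any function of $(X,X')$ has cost $2(h+h')$.

**Proposition 10.** Let $L\ge\log N$, $1/N\le\tau\le1$ and $\eta_j=\tau2^{-j}$. To each $u\in\mathcal K$ one can assign functions $f_0,\dots,f_J$ and integers $h_0,\dots,h_J$ such that $(f_0,\dots,f_j)$ has cost $h_j$ and
$$\mu\{|\hat u-f_j|>\eta_j\}\le\frac1{sL\eta_j^2},\qquad\sum_{j=0}^J\eta_j^2h_j\le C\Lambda(L).\tag{5}$$

*Proof.* Put $A_0=s/\log N$. Write $u=u^\flat+u^\sharp$, where $u^\sharp$ consists of the coordinates of modulus greater than $1/A_0$. Then $u^\flat$ is $A_0$-flat, and $\|u^\sharp\|_1\le A_0\|u\|_2^2\le1/\log N$.

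**Step 1: finding the relevant frequencies.** We grow a set $U$, initially empty, in stages $j=0,\dots,J$. During stage $j$, put
$$u^\circ=u^\flat1_{U^c},\qquad E=\{|\widehat{u^\circ}|>\eta_j/2\}.$$
If $\mu(E)\le1/(sL\eta_j^2)$, the stage ends and we set $U_j=U$.

Otherwise choose $v^\circ$ with $|v^\circ|=1_E/|E|$ and $[u^\circ,v^\circ]\ge\eta_j/2$. Maximize
$$\frac{|[u_1,v_1]|}{\sqrt{\|u_1\|_1\|v_1\|_1}}$$
over nonzero $u_1,v_1$ with $|u_1|\le|u^\circ|$ and $|v_1|\le|v^\circ|$. The ratio is at most $\sqrt{\|u_1\|_1\|v_1\|_1}$, so the maximum $\rho\ge\eta_j/2$ is attained.

For a maximizer put $p=\|u_1\|_1$, $q=\|v_1\|_1$ and $\theta=\rho/\sqrt{pq}$. Then
$$1\le\theta^{-2}\le4pq/\eta_j^2.\tag{6}$$
The normalized vectors $u_2=u_1/p$ and $v_2=v_1/q$ satisfy $|[u_2,v_2]|=\theta$. By maximality,
$$|[u',v']|\le\theta\sqrt{\|u'\|_1\|v'\|_1}\quad\text{whenever }|u'|\le|u_2|,\ |v'|\le|v_2|.$$
Deleting a coordinate $a$ with $t=|u_2(a)|>0$ gives
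$$\theta-t|\hat v_2(a)|\le\theta\sqrt{1-t}\le\theta(1-t/2).$$
So $|\hat v_2|\ge\theta/2$ on $\operatorname{supp}u_2$. Symmetrically, $|\hat u_2|\ge\theta/2$ on $\operatorname{supp}v_2$.

Round $\theta$, $pA_0$ and $q|E|$ down to integer powers of two, and call the results $\eta$, $A$ and $B$. By (6) they lie in $[N^{-C},N]$, and
$$\frac N{AB}\le\frac4{pqA_0\mu(E)}\le\frac{4L\eta_j^2\log N}{pq}\le64L^2\eta^2\le L^3\eta^2 .$$
Thus $(u_2,v_2)$ is critical, with $L^3$ in place of $L$. Note that $\lambda(L^3)\le C\lambda(L)$.

Proposition 6 supplies a set of size at most $Qps$ that carries $|u^\circ|$-mass at least $cp$. By (6), this set and the parameters $\eta,A,B$ can be specified with
$$C\eta^{-2}\Lambda\le Cp\,\eta_j^{-2}\Lambda$$
bits. Add the set to $U$ and repeat.

Each step removes mass at least $cp$ from $u^\circ$. So the sum of $p$ over all steps of all stages is at most $C$. Since $p\ge\eta_j^2/4$, every stage ends. If stage $j$ uses $b_j$ bits, including an end mark, then
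$$|U_J|\le Qs,\qquad\sum_j\eta_j^2b_j\le C\Lambda.\tag{7}$$

**Step 2: approximating the coefficients.** List $U_J$ as $a_1,a_2,\dots$ in order of arrival, breaking ties by a fixed order on $G$. Let $n=\lceil Qs\rceil$, with $Q$ as in (7), and use the index set
$$(\{1,\dots,n\}\times\Omega)\ \sqcup\ (G\times\Omega)\ \sqcup\ \{*\}.$$
Define a probability vector $\pi$ on it as follows. On the first block, $\pi(k,\omega)=\pi_{u^\flat}(a_k,\omega)$, with value zero for $k>|U_J|$. On the second block, $\pi=\pi_{u^\sharp}$. The remaining mass is at $*$.

Let $w$ initially give mass $1/3$ to each block, uniformly within the block. Then
$$\mathrm{KL}(\pi\|w)\le\log(12n/A_0)+\|u^\sharp\|_1\log(12N)+\log3\le C\lambda .$$

On the first block put $\varphi_{j,x}(k,\omega)=\omega e(a_k,x)$ for $k\le|U_j|$, and zero for larger $k$. On the other blocks put $\varphi_{j,x}=\varphi_x$. These vectors are determined by stages $0,\dots,j$ of Step 1, and
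$$\langle\pi,\varphi_{j,x}\rangle=\hat u(x)-\widehat{u^\flat1_{U_j^c}}(x).$$

For $j=0,\dots,J$ in turn, update $w$ as long as some $x$ has $|\langle\pi-w,\varphi_{j,x}\rangle|>\eta_j/2$. Then set $f_j(x)=\langle w,\varphi_{j,x}\rangle$, and keep $w$ for the next value of $j$. The stopping rule of Step 1 gives the first inequality in (5).

By Lemma 4, the numbers $n_j$ of updates satisfy $\sum_j\eta_j^2n_j\le C\lambda$. Each update is recorded with $C\log N$ bits. So $(f_0,\dots,f_j)$ has cost
$$h_j=\sum_{i\le j}\big(b_i+\lceil C(n_i+1)\log N\rceil\big).$$
Since $\sum_{j\ge i}\eta_j^2\le\frac43\eta_i^2$, the second inequality in (5) follows from this and (7). ∎

## 5. Proof of Theorem 1

By homogeneity, it suffices to consider $u\in\mathcal K$ with $\|u\|_2^2=1/s$.

We use the following union bound. Suppose $X$ has cost $h$, and to each value of $X$ and each integer $t$ we attach an event of probability at most $2e^{-20t}$. Then with probability at least $1-N^{-18}$, none of the events attached to the pairs $(X(u),h(u))$ occurs. Indeed, $\sum_{t\ge\log N}2e^{-19t}\le N^{-18}$.

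For a fixed set $D$ and $T\ge2$ we have $\mathbb E\,T^{m\mu_m(D)}\le\exp(Tm\mu(D))$. So if sets $D=D(u)$ have cost $h$, then with probability at least $1-N^{-18}$,
$$\mu_m(D)\le\frac{T\mu(D)+20h/m}{\log T}\quad\text{for all }u\in\mathcal K.\tag{8}$$

### 5.1. Truncation

Apply Proposition 10 with $\tau=1$ and $L=L_0:=\log^4N$. For $j<J$, let $E_j$ be the set of $x$ for which $j$ is the first index with $|f_j(x)|>2\cdot2^{-j}$. Let $E_J$ be the rest of $G$. Then $(E_0,\dots,E_j)$ has cost $h_j$, and by (5),
$$\sum_j4^{-j}\mu(E_j)\le\sum_{j<J}4^{-j}\mu\{|\hat u|>2^{-j}\}+\frac J{sL_0}+4^{-J}\le\frac4s.\tag{9}$$

Define $\psi_u=\min(|\hat u|,16\cdot2^{-j})^2$ on $E_j$. We claim that, pointwise,
$$0\le|\hat u|^2-\psi_u\le256\sum_{j<J}4^{-j}\,1\{|\hat u-f_j|>6\cdot2^{-j}\}.\tag{10}$$
To see this, suppose $x\in E_k$ and $|\hat u(x)|>16\cdot2^{-k}$. Since $|\hat u|\le1$, there is $j\ge0$ with $8\cdot2^{-j}<|\hat u(x)|\le16\cdot2^{-j}$. Then $j<k$, so $|f_j(x)|\le2\cdot2^{-j}$, and (10) follows.

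Integrating (10) and using (5), we get
$$0\le\|u\|_2^2-\mu(\psi_u)\le\frac{256J}{sL_0}\le\frac\delta{2s}.\tag{11}$$

**Lemma 11.** If $m\ge C_\delta s\Lambda(L_0)$, then with probability at least $1-N^{-11}$,
$$\Delta:=\sup_{u\in\mathcal K}|\mu_m(\psi_u)-\mu(\psi_u)|\le\frac\delta{2s}.$$

*Proof.* Let $\gamma$ be a sufficiently small multiple of $\delta$ with $1/\gamma$ an integer, and assume $m\ge\gamma^{-5}s\Lambda(L_0)$. We have $0\le\psi_u\le1$ and $\mu(\psi_u^2)\le1/s$. By Talagrand's inequality with $t=11\log N$, it suffices to prove $\mathbb E\Delta\le C\gamma/s$. By symmetrization, with independent random signs $\varepsilon_i$,
$$\mathbb E\Delta\le\frac2m\,\mathbb E\sup_u\Big|\sum_i\varepsilon_i\psi_u(x_i)\Big| .$$

Put $k_j=m\mu_m(E_j)$. By (5), (9) and (8) with $T=2$, with probability at least $1-N^{-17}$,
$$\sum_j4^{-j}k_j\le Cm/s\quad\text{for all }u.\tag{12}$$
Fix $x_1,\dots,x_m$ with this property.

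*Predicting the values.* Given $u$, visit the indices $i$ with $x_i\in E_0$ in increasing order, then those with $x_i\in E_1$, and so on. Maintain a probability vector $w$ on $(G\times\Omega)\cup\{*\}$, initially uniform. At an index with $x_i\in E_j$, set
$$y_i=\langle w,\varphi_{x_i}\rangle,\qquad z_i=\min(|y_i|,16\cdot2^{-j})^2 .$$
If $|y_i-\hat u(x_i)|>\gamma2^{-j}$, call $i$ a *mistake* and update $w$, using Lemma 4 with $\pi=\pi_u$ and $\eta=\gamma2^{-j}$.

The initial relative entropy is at most $\log(4N+1)$. So the numbers $\nu_j$ of mistakes at level $j$ satisfy $\sum_j4^{-j}\nu_j\le C\gamma^{-2}\log N$. Hence
$$\sum_i|z_i-\psi_u(x_i)|\le C\sum_j4^{-j}(\gamma k_j+\nu_j)\le C\gamma m/s.\tag{13}$$

*Counting the predictions.* Split the indices at level $j$ into consecutive blocks of length $\gamma^{-2}$, the last possibly shorter. For each block, record the positions of the mistakes, the two bits of each update, and an end mark. This takes at most
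$$\beta_j=C\big(1+\gamma^2k_j+\nu_j\log(1/\gamma)\big)$$
bits.

The vector $z^{(j)}=(z_i1_{\{x_i\in E_j\}})_{i\le m}$ is determined by $E_0,\dots,E_j$ and the records of levels $0,\dots,j$. So it has a cost $h_j'\le C(h_j+\beta_0+\dots+\beta_j)$, and
$$\sum_j4^{-j}h_j'\le C\big(\Lambda(L_0)+\gamma^2m/s+\gamma^{-3}\log N\big)\le C\gamma^2m/s.\tag{14}$$

*Summing over the levels.* By Hoeffding's inequality and the union bound, with probability at least $1-N^{-17}$ over the signs, all $u$ and $j$ satisfy
$$|\langle\varepsilon,z^{(j)}\rangle|\le C\|z^{(j)}\|_2\sqrt{h_j'}\le C4^{-j}\sqrt{k_jh_j'} .$$
By Cauchy–Schwarz, (12) and (14), the sum over $j$ is at most $C\gamma m/s$. With (13), this gives
$$\sup_u\Big|\sum_i\varepsilon_i\psi_u(x_i)\Big|\le C\gamma m/s.$$
On the exceptional events the supremum is at most $m$. Therefore $\mathbb E\Delta\le C\gamma/s+4N^{-17}\le C\gamma/s$. ∎

### 5.2. The lower bound

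By Lemma 11 and (11),
$$\|\Gamma u\|_2^2\ge\mu_m(\psi_u)\ge\|u\|_2^2-\delta/s\quad\text{for all }u\in\mathcal K .$$
Since $\lambda(L_0)\le C\log\log N(\log\log\log N)^2$, this proves (a).

### 5.3. The upper bound

Under the hypothesis of (b), Lemma 11 still applies. It remains to prove that $\mu_m(|\hat u|^2-\psi_u)\le\delta/(2s)$ for all $u\in\mathcal K$, with probability at least $1-N^{-11}$.

Put $L_i=L_0^{2^i}$, and let $I$ be the least index with $L_I\ge N^6$. Then $I\le C\log\log N$ and $L_I\le N^{12}$. For $0\le i\le I$ let
$$\tau_i=\max\{(i+1)^{-2},(I+1)^{-1}\},$$
so that $\tau_0=1$ and $\sum_i\tau_i<3$.

Apply Proposition 10 with parameters $(L_i,\tau_i)$ to obtain $f_j^i$ and $h_j^i$, taking $f_j^0=f_j$. For $i=I$ the exceptional sets in (5) have measure less than $1/N$, so they are empty. For $1\le i\le I$ define
$$D_j^i=\{|f_j^{i-1}-f_j^i|>(\tau_{i-1}+\tau_i)2^{-j}\}.$$
By the triangle inequality,
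$$\{|\hat u-f_j|>6\cdot2^{-j}\}\subset\bigcup_{i=1}^ID_j^i .$$

The set $D_j^i$ has cost $2(h_j^{i-1}+h_j^i)$. By (5), its measure is at most $2\cdot4^j/(\tau_i^2sL_{i-1})$. Apply (8) to it with $T=\sqrt{L_{i-1}}$. By (10) and (5), with probability at least $1-N^{-17}$, all $u\in\mathcal K$ satisfy
$$\mu_m(|\hat u|^2-\psi_u)\le C\sum_{i=1}^I\tau_i^{-2}\left(\frac J{s\sqrt{L_{i-1}}}+\frac{\Lambda(L_i)}{m\log L_i}\right).$$

We have $\tau_i^{-2}=\min\{(i+1)^4,(I+1)^2\}$ and
$$\frac{\Lambda(L_i)}{\log L_i}\le2^{-i}\sigma+C\log N(\log\log N)^2 .$$
Therefore
$$\mu_m(|\hat u|^2-\psi_u)\le\frac C{s\log N}+\frac{C\big(\sigma+\log N(\log\log N)^5\big)}m\le\frac\delta{2s}.$$
This proves (b) and completes the proof of Theorem 1. ∎

**Remark.** The preprint [Ra] enters only through Lemma 3. Sanders's earlier theorem [Sa] gives the same covering statement with $d=O(\log^{3+o(1)}(2D))$. Using it, or else the trivial family $\mathcal P=\{G\}$, one may take $\lambda(L)=\min\{\log^4L,\log N\}$ in the range $L\le N^{36}$ that we use. The proof then gives (a) with $\sigma+\log N(\log\log N)^4$ and (b) with $\sigma+\log^{7/4}N(\log\log N)^3$. For cyclic groups both are still $o(\log^2N)$.
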